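\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\etal{{\em et al.\ }}
\def\F{{\cal F}}\def\X{{\cal X}}\def\Y{{\cal Y}}\def\bB{{\bf B}}
\def\E{{\rm E}}\def\sm{\setminus}\def\La{\Lambda}\def\ls{\lesssim}
\def\lf{\lfloor}\def\rf{\rfloor}\def\lc{\lceil}\def\rc{\rceil}
\def\pf{\noindent{\em Proof}\quad}
\newtheorem{prop}{Proposition}\newtheorem{theo}{Theorem}\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}\newtheorem{cor}{Corollary}

\begin{document}
\title{An Exponentially Improved Bound for\\ Pooling Designs with Error Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\it Abstract}\vspace{5mm}

{\narrower A non-adaptive pooling design uses $v$ simultaneous tests to find the bad objects among $n$. Balding and Torney required the outcomes either to identify the bad objects or to show that there are more than $p$ of them, even when $q$ tests fail. For $p=2$ and fixed $q$, their upper bound on $n$ grows like $(5/4)^v$, a rate found in 1982 by Erd\H{o}s, Frankl and F\"uredi and by D'yachkov and Rykov. We prove that this rate cannot be attained: $n\le(5/4-\epsilon)^v$ for an absolute constant $\epsilon>0$. We deduce that the Balding--Torney bound is too large by an exponential factor whenever $q/v$ stays away from one, and that the D'yachkov--Rykov bound on the rate is not sharp for any $p\ge2$. For large $p$, a separate argument lowers the leading constant in the latter bound from $2$ to $1.16$.\smallskip}

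\section{Introduction}

Suppose that a few of $n$ objects are bad, and that one test reveals whether a chosen set of objects, called a pool, includes a bad one. If every pool must be fixed before any outcome is seen, how many pools are needed to find the bad objects? The question arises in the screening of clone libraries and, under the name of superimposed codes, in information retrieval (Kautz \& Singleton \cite{ks}).

Balding \& Torney \cite{bt} asked for designs which either identify every bad object or report that there are more than $p$ of them, and which still do so when as many as $q$ of the $v$ tests give no result. Represent each object by the set of pools in which it is placed. They showed that the requirement is met exactly when each of these sets keeps more than $q$ points after the points of any $p$ others are removed. For $q=0$ such a family is called $p$-cover-free. Their main theorem bounds $n$ for $p=2$ and every $q$. The bound is attained when a suitable Steiner system exists, and for fixed $q$ it has order $(5/4)^v$.

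The base $5/4$ goes back to Erd\H{o}s \etal \cite{eff} and to D'yachkov \& Rykov \cite{dr}. The latter authors also bounded the rate $v^{-1}\log_2n$ for every $p$, their bound being $(2+o(1))p^{-2}\log_2p$ for large $p$. Ruszink\'o \cite{rus} and F\"uredi \cite{fur} gave combinatorial proofs with larger constants. To our knowledge none of the exponents in \cite{dr} has since been lowered; see \cite{drdl,hmst}. Recent progress concerns other regimes, such as the cases of equality for sets of a given size (Chin \cite{chi}) and the least $v$ for which pooling beats individual testing (Huang \& Liu \cite{hl}, Hu \& Zhang \cite{hz}).

In Theorem 1 we replace $5/4$ by a smaller constant. Theorem 2 gives an exponential improvement of the Balding--Torney bound throughout the range in which $q/v$ stays away from one, and Theorem 3 improves the D'yachkov--Rykov bound for every $p\ge2$. We do not determine the true rate. For $p=2$, random constructions give rate $0.182$ \cite{eff,drr}, against $\log_2(5/4)=0.3219\ldots$, and our gain on the upper bound, which we have not computed, is very small. For large $p$ a factor of order $\log p$ still separates the upper and lower bounds.

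The proof of Theorem 1 starts from the count of private subsets used in \cite{eff} and \cite{bt}. It then follows Delsarte \cite{del} in testing a distribution of distances against a polynomial. Its last step is an elementary relative of the estimates of Borwein \etal \cite{bek} for polynomials with bounded coefficients. A comparable barrier, the base $3/2$ for trifferent codes, was broken very recently in \cite{tri} by an argument which also begins with weighted sums over pairs of codewords. No result of that paper is used here.

\section{Definitions and statement of results}

Let $\X_v$ be the set of subsets of $\{1,\ldots,v\}$ and let $\X_v^k$ consist of those of size $k$. We call $\F\subseteq\X_v$ a {\em $(p,q)$-family} if
\begin{equation}|B\sm(C_1\cup\cdots\cup C_i)|>q\end{equation}
whenever $B\in\F$, $0\le i\le p$ and $C_1,\ldots,C_i\in\F\sm\{B\}$. These are the duals of the $(p,q)$-solutions of \cite{bt}. Write $n_p(v,q)$ for the largest size of such a family, and put
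\begin{equation}R_p=\limsup_{v\to\infty}v^{-1}\log_2n_p(v,0).\end{equation}
Given $\F$, let $L(Y)$ be the number of its members which contain the set $Y$. As in \cite{eff}, $Y$ is {\em private} if $L(Y)=1$. We write $h$ for the binary entropy function and define
\begin{equation}f_p(u)=h(u/p)-u\,h(1/p),\qquad0\le u\le1.\end{equation}

Theorem 2 of \cite{bt} states that $n_2(v,q)$ is at most
\begin{equation}n^*(v,q)=\max_t\binom vt\binom{2t+q-1}{t}^{-1}.\label{bt}\end{equation}
The bound of \cite{dr} is $R_p\le\bar R_p$, where $\bar R_2=\max f_2=\log_2(5/4)$ and, for $p\ge3$, $\bar R_p$ is the positive solution of
\begin{equation}\bar R_p=f_p\bigl(1-\bar R_p/\bar R_{p-1}\bigr).\label{rec}\end{equation}
All three of our proofs use the following well-known estimate.

\begin{prop}[Johnson \cite{joh}] Suppose that $N$ subsets of a $u$-set each have size $x$, and that any two of them share at most $\lambda$ points, where $0\le\lambda<x^2/u$. Then $N\le x/(x^2/u-\lambda)$.\label{john}\end{prop}

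\pf The sum over all points of the squared number of sets containing the point is at least $N^2x^2/u$ and at most $Nx+N^2\lambda$.\vskip3mm

\begin{theo} There is an absolute constant $\epsilon>0$ such that, for all sufficiently large $v$ and all $q\ge0$,
\begin{equation}n_2(v,q)\le(5/4-\epsilon)^v.\end{equation}
Equivalently, $R_2<\log_2(5/4)$.\end{theo}

\begin{cor} The same bound holds for designs which are required only to distinguish between sets of at most three bad objects.\end{cor}

Indeed, if $B\subseteq C\cup C'$ then the sets of bad objects $\{C,C'\}$ and $\{B,C,C'\}$ give the same outcomes.

\begin{theo} For each $\xi_0<1$ there is a constant $c>0$ such that, for all sufficiently large $v$ and all $0\le q\le\xi_0v$,
\begin{equation}n_2(v,q)\le e^{-cv}\,n^*(v,q).\end{equation}\end{theo}

The new content of Theorem 2 lies in the case $q=o(v)$. When $q$ is proportional to $v$, a regime studied by D'yachkov \etal \cite{drr}, a simple argument of Elias type suffices.

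\begin{theo} We have $R_p<\bar R_p$ for every $p\ge2$. Moreover, as $p\to\infty$,
\begin{equation}R_p\le(\theta^2+o(1))\frac{\log_2p}{p^2},\label{asy}\end{equation}
where $\theta\in(0,\pi/2)$ solves $\theta\tan\theta=2$, so that $\theta^2<1.16$.\end{theo}

\section{Proof of Theorem 1}

The plan is as follows. In a family of $k$-sets which nearly attains the rate $\log_2(5/4)$, a random subset of a member becomes private very abruptly as its size passes $k/2$. From this we show that the distribution of the subset has almost no harmonic components of intermediate degree (Proposition \ref{gap}). Next, a typical subset just above the threshold remains private when many of its points are removed. This produces a great many private sets below the threshold, where an average set lies in exponentially many members. The components of high degree are too small to account for these sets, and the components of low degree vary too slowly.

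We begin with a construction which applies to any $\F\subseteq\X_v^k$ of size $n$. Choose $\bB\in\F$ uniformly, put its points in a uniformly random order, and let $Y_y$ be the set of the first $y$ points. Define
\begin{equation}\La_y=\frac1n\binom vy\binom ky^{-1},\qquad\mbox{so that}\qquad\frac{\La_{y+1}}{\La_y}=\frac{v-y}{k-y}.\end{equation}
Then $\Pr[Y_y=Y]=\La_yL(Y)/\binom vy$, and hence
\begin{equation}\Pr[Y_y\mbox{ is private}]\le\La_y.\label{priv}\end{equation}
Given $Y_y$, each of its $\binom{v-y}{j}$ supersets $Y$ of size $y+j$ equals $Y_{y+j}$ with probability $L(Y)/(L(Y_y)\binom{k-y}{j})$. Therefore
\begin{equation}\Pr[L(Y_{y+j})\le\ell\mid Y_y]\le\frac{\ell\,\La_{y+j}}{L(Y_y)\,\La_y}.\label{ext}\end{equation}
If $\F$ is a $(2,0)$-family then at least one of $Y_y$ and $\bB\sm Y_y$ is private, so (\ref{priv}) gives
\begin{equation}\Pr[L(Y_y)\ge2]\le\La_{k-y}.\label{comp}\end{equation}

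Suppose that Theorem 1 is false. Every $(2,q)$-family is a $(2,0)$-family, so along a sequence of values of $v$ there are $(2,0)$-families of size $n\ge(5/4)^ve^{-o(v)}$. At the cost of a factor $v+1$ we may assume that all members have the same size $k$. Put $t=\lf k/2\rf$. By (\ref{priv}) and (\ref{comp}) we have $2\La_{k-t}\ge1$, while by Stirling's formula
\[\log_2\La_{k-t}=vf_2(k/v)-\log_2n+o(v).\]
The function $f_2$ attains its maximum $\log_2(5/4)$ only at $2/5$. Hence $k/v\to2/5$ and $\log\La_t=o(v)$.

Choose an integer $b=b(v)$ such that $b=o(v)$ and $\log v+|\log\La_t|=o(b)$. Put $\omega=4^{-110}$ and
\begin{equation}a=4b,\quad w=50a,\quad m=w/\omega,\quad d=100m,\quad r=d/b,\quad K=4^{b/(5r)}.\end{equation}
Thus $a,w,m,d$ are fixed integer multiples of $b$, and $r$ is an absolute constant. We write $X\ls X'$ if $X\le e^{o(b)}X'$, uniformly in any indices which occur. This notation absorbs powers of $v$ and factors $(1+o(1))^{O(d)}$, and hence also $e^{O(d^2/v)}$. On the other hand, $X\ls K^{-1}$ implies $X=o(1)$. Since $\La_{y+1}/\La_y=4+o(1)$ for $y=t+O(d)$, we have
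\begin{equation}\La_{t+i}=4^ie^{o(b)}\qquad(|i|\le4d).\label{four}\end{equation}
From now on $v$ is assumed to be sufficiently large.

\begin{lem} If $0\le i\le d$ and $2\le\ell\le4^d$ then $\Pr[L(Y_{t+i})\ge\ell]\ls4^{-i}/\ell$.\label{tail}\end{lem}

\pf Put $y=t+i$ and let $j\ge0$ be the largest integer with $\La_{y+j}/\La_y\le\ell/2$. Then $j\le2d$ and $\ell\ls4^j$. By (\ref{ext}), if $L(Y_y)\ge\ell$ then $Y_{y+j}$ fails to be private with conditional probability at least $1/2$. By (\ref{comp}) and (\ref{four}), the probability in question is therefore at most $2\La_{k-y-j}\ls4^{-i-j}$.\vskip3mm

We need an exponential improvement of this estimate at $i=0$. It can be had by discarding some values of $Y_{t+d}$.

\begin{lem} There is a collection $\Y$ of private $(t{+}d)$-sets such that $\Pr[Y_{t+d}\in\Y]\ge1/2$ and
\begin{equation}\Pr[L(Y_t)\ge\ell\mid Y_{t+d}=Y]\ls K^{-2}/\ell\end{equation}
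for every $Y\in\Y$ and every power of two $\ell$ with $2^a\le\ell\le4^d$.\label{tail2}\end{lem}

\pf For such an $\ell$ put $\ell'=\ell\,4^{-b}K^{-3}$, which is at least $2$. Let $H$ be the event $L(Y_t)\ge\ell$ and let $H'$ be the event $L(Y_{t+b})\ge\ell'$. Lemma \ref{tail} and (\ref{ext}) give
\[\Pr[H']\ls K^3/\ell,\qquad\Pr[H\sm H']\ls\Pr[H]\,4^b\ell'/\ell\ls K^{-3}/\ell.\]
Let $\Y$ consist of the private $(t{+}d)$-sets $Y$ such that, for all these $\ell$,
\begin{equation}\Pr[H'\mid Y_{t+d}=Y]\le K^4/\ell,\qquad\Pr[H\sm H'\mid Y_{t+d}=Y]\le K^{-2}/\ell.\label{mark}\end{equation}
There are $O(d)$ values of $\ell$, so Markov's inequality and Lemma \ref{tail} show that $\Pr[Y_{t+d}\in\Y]=1-o(1)$.

For the rest of the proof, condition on $Y_{t+d}=Y\in\Y$. The sets $X_i=Y_{t+ib}\sm Y_{t+(i-1)b}$, $1\le i\le r$, form a uniformly random $r$-tuple of disjoint elements of $\Omega$, the set of $b$-subsets of $Y$. Let $H_i$ be the event $L(Y_t\cup X_i)\ge\ell'$. It depends only on the $X_j$ with $j\ne i$, and $H_1=H'$. By symmetry,
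\[\Pr[H]\le r\Pr[H\sm H']+\Pr[H_1\cap\cdots\cap H_r].\]
Let ${\cal S}\subseteq\Omega^r$ be the set of tuples for which all the $H_i$ occur, and let ${\cal S}_i$ be its projection omitting coordinate $i$. Then $|{\cal S}_i|\le\Pr[H']\,|\Omega|^{r-1}$, and the Loomis--Whitney inequality \cite{lw} states that $|{\cal S}|^{r-1}\le\prod_i|{\cal S}_i|$. The number of $r$-tuples of disjoint sets is $e^{-O(d^2/v)}|\Omega|^r$. Hence
\[\Pr[H_1\cap\cdots\cap H_r]\ls(K^4/\ell)^{r/(r-1)}\le K^8\ell^{-1-1/r}\le K^{-2}/\ell,\]
because $\ell^{1/r}\ge4^{2b/r}=K^{10}$. Together with (\ref{mark}), this proves the lemma.\vskip3mm

Write $\Pr^*$ and $\E^*$ for probability and expectation given $Y_{t+d}\in\Y$. Functions on $\X_v^y$ are given the inner product and norm of the uniform probability measure, and densities are taken with respect to that measure. Let $Df(Z)$ be the average of $f$ over the supersets of $Z$ with one more point, and let $Uf(Y)$ be the average of $f$ over the subsets of $Y$ with one point fewer. These operators are adjoint. If $f$ is the density of a random set, then $Df$ is the density obtained by deleting a uniformly chosen point from it.

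For $y\le t+d$ and $B\in\F$, define
\begin{equation}g_{y,B}(Y)=\binom vy{\Pr}^*[\bB=B,\ Y_y=Y],\qquad g_y=\sum_Bg_{y,B}.\end{equation}
Then $Dg_{y,B}=g_{y-1,B}$. Also $g_{y,B}$ vanishes outside the subsets of $B$ and is at most $2\La_y$. The sets in $\Y$ are private, so $g_{t+d}\le2\La_{t+d}$, and $D$ does not increase the maximum of a function. Thus
\begin{equation}g_y(Y)\le2\La_yL(Y)\qquad\mbox{and}\qquad g_y(Y)\ls4^d.\label{gb}\end{equation}

\begin{lem} For $0\le i\le d$ we have
\begin{equation}\sum_{B\ne C}\langle g_{t+i,B},g_{t+i,C}\rangle\ls1\qquad\mbox{and}\qquad\|g_{t+i}\|^2\ls4^i.\label{off}\end{equation}
Further, if an event $A$ has $\Pr^*[A]\ls4^{-a}$, then $\E^*[1_A\,g_t(Y_t)]\ls K^{-2}$.\label{second}\end{lem}

\pf Below, $\ell$ runs over powers of two. The sum in (\ref{off}) is the expectation under $\Pr^*$ of $\sum_{C\ne\bB}g_{t+i,C}(Y_{t+i})$. This quantity is zero when $Y_{t+i}$ is private, so by (\ref{gb}) it is always
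\[\ls\sum_{2\le\ell\le4^d}4^i\ell\,1[L(Y_{t+i})\ge\ell].\]
Lemma \ref{tail} gives the first bound. The second follows because $\sum_B\|g_{t+i,B}\|^2\le2\La_{t+i}$. Similarly,
\[g_t(Y_t)\ls2^a+\sum_{2^a\le\ell\le4^d}\ell\,1[L(Y_t)\ge\ell].\]
Hence Lemma \ref{tail2} gives $\E^*[1_A\,g_t(Y_t)]\ls2^{-a}+K^{-2}\ls K^{-2}$.\vskip3mm

We recall some standard facts about the Johnson scheme (Delsarte \cite{del}; see also Filmus \cite{fil}). Let $y\le v/2$. A function of $Y\in\X_v^y$ has {\em degree at most $J$} if it is a linear combination of the indicators $1[S\subseteq Y]$ with $|S|\le J$. Every function is an orthogonal sum $f=f^{(0)}+\cdots+f^{(y)}$, in which $f^{(0)}+\cdots+f^{(J)}$ is the projection of $f$ on the functions of degree at most $J$. The operator $D$ respects this decomposition, and $UD$ multiplies $f^{(j)}$ by
\begin{equation}\pi_j(y)=\frac{(y-j)(v-y+1-j)}{y(v-y+1)}=1-\frac{j(v+1-j)}{y(v-y+1)}.\label{eig}\end{equation}
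In particular $\|Df^{(j)}\|^2=\pi_j(y)\|f^{(j)}\|^2$.

Write $\pi_j=\pi_j(t+d)$. For $y=t+O(d)$ and $j\le y$ we have, uniformly,
\[\pi_j(y)=\Bigl(1-\frac{5j}{v}\Bigr)\Bigl(1-\frac{5j}{4v}\Bigr)+o(1).\]
It follows that $\pi_j\le1-4\omega$ for $j>\omega v$, that $\pi_j(y)\le1/2$ for $j>v/10$, and that $\pi_j\ge1/3$ for $j\le v/10$. In the last range $\pi_j(y)=(1+o(1))\pi_j$, so for any function $f$ on such a level $y$,
\begin{equation}\|D^sf^{(j)}\|^2=\pi_j^s\,e^{o(b)}\|f^{(j)}\|^2\qquad(j\le v/10,\ s\le d).\label{down}\end{equation}

\begin{prop} For every $j\le v/10$ we have $\|g_{t+a}^{(j)}\|^2\ls\pi_j^{m-a}$.\label{gap}\end{prop}

\pf Put $f=g_{t+d}$ and $f_B=g_{t+d,B}$. The operator $M=UD$ on $\X_v^{t+d}$ is self-adjoint with spectrum in $[0,1]$. It describes the walk which deletes a random point and then adds a random point. Call $|Y\sm Y'|$ the distance between $Y$ and $Y'$. After $s$ steps the walk is at some distance $i\le s$ from its start, and by symmetry it is uniform among the sets at that distance. For $i\le d$, the operator $U^iD^i$ moves to distance exactly $i$ with probability $\binom{v-t-d}{i}/\binom{v-t-d+i}{i}=e^{-o(b)}$. Thus $M^s\ls\sum_{i\le s}U^iD^i$ entry by entry, and (\ref{off}) gives
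\begin{equation}0\le\sum_{B\ne C}\langle f_B,M^sf_C\rangle\ls1\qquad(0\le s\le d).\label{mom1}\end{equation}

Now let $s\le2d$. Each step increases the distance by one, except with conditional probability $O(d/v)$, and no step decreases it by more than one. The final distance $i$ therefore satisfies $\E\,4^{s-i}\le(1+O(d/v))^s\ls1$. If the walk starts inside $B$ then, given $i$, it ends inside $B$ with probability $\binom{k-t-d}{i}/\binom{v-t-d}{i}\ls4^{-i}$. Since $f_B\ls4^d$, we obtain
\begin{equation}\sum_B\langle f_B,M^sf_B\rangle\ls4^{d-s}\qquad(0\le s\le2d).\label{mom2}\end{equation}

We combine these moments by means of a polynomial with a zero of high order at $1/4$, namely
\begin{equation}\chi(x)=x^{93m}\beta(x)^{2m},\qquad\beta(x)=\frac{(4x-1)(1+x)^2}{12}.\end{equation}
It has degree $99m=d-m$ and is non-negative on $[0,1]$. We need three further properties.

First, if $x=e^{\sqrt{-1}\,\vartheta}$ and $\sigma=\sin^2(\vartheta/2)$, then $|\beta(x)|^2=(1+16\sigma/9)(1-\sigma)^2\le1$. So $|\chi|\le1$ on the unit circle, and every coefficient of $\chi$ has modulus at most one. By (\ref{mom1}),
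\begin{equation}\Bigl|\sum_{B\ne C}\langle f_B,\chi(M)f_C\rangle\Bigr|\ls1.\label{chi1}\end{equation}

Second, for $0\le z\le1$ we have $z^{93m}(1-z)^{2m}\le(2/93)^{2m}$, as the maximum occurs at $1-z=2/95$. Applying this to $1/z$ when $z>1$, we find that
\[z^{93m}(1-z)^{2m}\le(2/93)^{2m}(1+z^{2d})\qquad(z\ge0).\]
On $[0,1]$ we have $\beta(x)^2\le(4x-1)^2/9$. Taking $z=4x$ and noting that $4^8<9\cdot93^2$, we get $\chi(x)\le4^{-d}(1+(4x)^{2d})$ there. By the spectral theorem and (\ref{mom2}),
\begin{equation}\sum_B\langle f_B,\chi(M)f_B\rangle\ls4^{-d}(4^d+4^{2d}4^{-d})\ls1.\label{chi2}\end{equation}

Third, $12(\beta(x)-x^3)=(1-x)(8x^2+x-1)$ is non-negative on $[1/3,1]$, so $\chi(x)\ge x^{d-m}$ on that interval. For $j\le v/10$, (\ref{chi1}) and (\ref{chi2}) now give
\[\pi_j^{d-m}\|f^{(j)}\|^2\le\langle f,\chi(M)f\rangle\ls1.\]
Since $g_{t+a}=D^{d-a}f$, the proposition follows from (\ref{down}).\vskip3mm

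For the remainder of the section, put
\begin{equation}y=t+a,\qquad g=g_y,\qquad\phi=\sum_{j\le\omega v}g^{(j)}.\end{equation}
By (\ref{off}) we have $\|\phi\|^2\le\|g\|^2\ls4^a$.

\begin{defin} Let $B\in\F$ and let $Y$ be a $y$-subset of $B$. The pair $(B,Y)$ is {\em loose} if some $C\in\F\sm\{B\}$ satisfies $B\sm Y\subseteq C$ and $|Y\cap C|\ge y/5$.\end{defin}

For each loose pair, fix such a $C$ and put $S=Y\cap C$. The set $Y\sm S=B\sm C$ is private, since any other member containing it would, together with $C$, cover $B$. Thus $Y$ remains private when any of the points of $S$ are deleted.

Let $G$ be the event that $(\bB,Y_y)$ is loose. On $G$, write $Y=Y_y$, choose distinct points $x_1,\ldots,x_w$ uniformly from $S$, and independently choose distinct points $x'_1,\ldots,x'_w$ uniformly from the complement of $Y$. For $I\subseteq\{1,\ldots,w\}$, let $Y^I$ be obtained from $Y$ by replacing $x_i$ with $x'_i$ for each $i\in I$. Define
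\begin{equation}\Phi(s)=\E^*\bigl[1_G\,\phi(Y^{\{1,\ldots,s\}})\bigr]\qquad(0\le s\le w),\end{equation}
and let $\nabla\Phi(s)=\Phi(s+1)-\Phi(s)$. Because $|S|\ge y/5$ and $w=o(v)$, any given sequence $x_1,\ldots,x_s$ is $\ls5^s$ times as likely as it would be if the points were drawn from the whole of $Y$. The next three lemmas show that $\Phi$ starts large, decays quickly and varies slowly.

\begin{lem} $\Phi(0)\ge1-o(1)$.\label{start}\end{lem}

\pf Fix a $(k{-}y)$-set $W$, and consider the members $B\supseteq W$ for which $(B,B\sm W)$ is not loose. The sets $B\sm W$ have size $y$, lie in a set of size $v-k+y=(4+o(1))y$, and pairwise share fewer than $y/5$ points. By Proposition \ref{john} there are at most $21$ of them. Hence the complementary event $G^c$ has $\Pr^*[G^c]\le42\La_{k-y}\ls4^{-a}$.

Let $\gamma$ be the density of $Y_y$ restricted to $G^c$, under $\Pr^*$. Then $D^a\gamma$ is the corresponding density of $Y_t$, and $0\le D^a\gamma\le g_t$. By Lemma \ref{second},
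\[\|D^a\gamma\|^2\le\langle D^a\gamma,g_t\rangle=\E^*[1_{G^c}\,g_t(Y_t)]\ls K^{-2}.\]
For $j\le\omega v$, (\ref{down}) and Proposition \ref{gap} now give
\[\|\gamma^{(j)}\|^2\|g^{(j)}\|^2\ls\pi_j^{-a}K^{-2}\pi_j^{m-a}\le K^{-2}.\]
Therefore $|\langle\gamma,\phi\rangle|\ls K^{-1}$. Finally $\Phi(0)=\langle g-\gamma,\phi\rangle=\|\phi\|^2-\langle\gamma,\phi\rangle$, and $\|\phi\|\ge\|g^{(0)}\|=1$.\vskip3mm

\begin{lem} For $0\le s\le w$ we have $|\Phi(s)|\ls4^a(4/5)^s$.\label{decay}\end{lem}

\pf Let $Z_s=Y\sm\{x_1,\ldots,x_s\}$, and let $\nu_s$ be the density of $Z_s$ restricted to $G$, under $\Pr^*$. Then $\nu_s$ has mean at most one, is supported on private sets, and satisfies $\nu_s\ls5^sg_{y-s}$. On private sets, (\ref{gb}) gives $g_{y-s}\ls4^{a-s}$. Hence
\begin{equation}\langle\nu_s,D^sg\rangle\ls4^{a-s},\qquad\|\nu_s\|^2\le\max\nu_s\ls4^a(5/4)^s.\label{nu}\end{equation}
In $g-\phi$, we treat the degrees above $v/10$ by the bound $\pi_j(\cdot)\le1/2$ and the remaining degrees by Proposition \ref{gap}. This gives
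\[\|D^s(g-\phi)\|^2\ls2^{-s}\|g\|^2+(1-4\omega)^{m-a}\ls4^a2^{-s},\]
since $(1-4\omega)^{m-a}\le e^{-2\omega m}=e^{-2w}$. Put $\Psi(s)=\langle\nu_s,D^s\phi\rangle$. By (\ref{nu}) and the Cauchy--Schwarz inequality,
\begin{equation}|\Psi(s)|\ls4^{a-s}+4^a(5/8)^{s/2}\ls4^a(5/8)^{s/2}.\label{psi}\end{equation}

It remains to pass from $\Psi$ to $\Phi$. The quantity $\Psi(s)$ averages $\phi$ over all $y$-sets containing $Z_s$, whereas $\Phi(s)$ averages over the $\binom{v-y}{s}$ of them which contain none of $x_1,\ldots,x_s$. Inclusion--exclusion and the exchangeability of the $x_i$ yield
\[\Phi(s)=\sum_{l=0}^s(-1)^l\binom sl\binom{v-y+s-l}{s-l}\binom{v-y}{s}^{-1}\Psi(s-l).\]
The ratio of the last two binomial coefficients is $\ls(s/(v-y))^l$. So (\ref{psi}) gives $|\Phi(s)|\ls4^a(\sqrt{5/8}+o(1))^s$, and $\sqrt{5/8}<4/5$.\vskip3mm

\begin{lem} For $0\le i\le w$ we have $|\nabla^i\Phi(0)|\ls4^a4^{-52i}$.\label{slow}\end{lem}

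\pf By exchangeability, $\nabla^i\Phi(0)=\E^*[1_G\,\delta_i]$, where
\[\delta_i=\sum_{I\subseteq\{1,\ldots,i\}}(-1)^{i-|I|}\phi(Y^I).\]
Let $\E_0$ refer to the experiment in which $Y$ is uniform in $\X_v^y$, the distinct points $x_1,\ldots,x_i$ are uniform in $Y$, and the distinct points $x'_1,\ldots,x'_i$ are uniform outside $Y$. We claim that
\begin{equation}\E_0\,\delta_i^2\le(13\omega)^i\|\phi\|^2.\label{diff}\end{equation}

The walk $UD$ stays where it is with probability $1/(v-y+1)$ and otherwise makes a uniformly random exchange. Hence (\ref{eig}) shows that any $\psi$ of degree at most $J$ satisfies
\begin{align*}\E_0\bigl(\psi(Y^{\{1\}})-\psi(Y)\bigr)^2&=\frac{2(v-y+1)}{v-y}\langle\psi,\psi-UD\psi\rangle\\&\le\frac{2Jv}{y(v-y)}\|\psi\|^2.\end{align*}
For $J=\lf\omega v\rf$ the last factor is $(12.5+o(1))\omega\le13\omega$, and this remains true if $v$ and $y$ are changed by $O(w)$. For fixed $x_1$ and $x'_1$, the difference $\psi(Y^{\{1\}})-\psi(Y)$ has degree at most $J$ as a function of $Y\sm\{x_1\}$, which is a uniform $(y{-}1)$-subset of the other $v-2$ points. Applying the inequality $i$ times proves (\ref{diff}).

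Under $\Pr^*$ and on $G$, the law of $(Y,x_1,\ldots,x_i,x'_1,\ldots,x'_i)$ has density $\ls5^ig(Y)$ with respect to the uniform experiment. By the Cauchy--Schwarz inequality,
\[|\nabla^i\Phi(0)|\ls5^i\|g\|\,(13\omega)^{i/2}\|\phi\|\ls4^a\bigl(5\sqrt{13\omega}\bigr)^i,\]
and $5\sqrt{13\omega}\le4^{-52}$.\vskip3mm

\noindent{\em Proof of Theorem 1}\quad The operator $1+\nabla$ shifts the argument of $\Phi$ by one. Expanding $1=((1+\nabla)-\nabla)^w$ gives
\begin{equation}\Phi(0)=\sum_{l=0}^w(-1)^l\binom wl\nabla^l\Phi(w-l).\label{newt}\end{equation}
For $l\le a$, the difference $\nabla^l\Phi(w-l)$ involves only values $\Phi(s)$ with $s\ge49a$, and $\sum_{l\le a}\binom wl\le(50e)^a$. By Lemma \ref{decay}, the total modulus of these terms is
\[\ls(50e)^a\,2^a\,4^a(4/5)^{49a}\le4^{-a}.\]
For $l>a$, Lemma \ref{slow} gives
\[|\nabla^l\Phi(w-l)|\le\sum_{i=0}^{w-l}\binom{w-l}{i}|\nabla^{l+i}\Phi(0)|\ls2^w4^a4^{-52a},\]
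so the total modulus of these terms is $\ls4^w4^{-51a}=4^{-a}$. Hence (\ref{newt}) gives $\Phi(0)=o(1)$, which contradicts Lemma \ref{start} and completes the proof.

\section{Proof of Theorem 2}

For $0\le\xi\le1$ define
\begin{equation}F(\xi)=\max_{0\le\tau\le(1-\xi)/2}\Bigl\{h(\tau)-(2\tau+\xi)\,h\Bigl(\frac{\tau}{2\tau+\xi}\Bigr)\Bigr\},\end{equation}
the expression in braces being zero at $\tau=0$. Stirling's formula applied to (\ref{bt}) gives $\log_2n^*(v,q)=vF(q/v)+o(v)$. The function $F$ is continuous, and $F(0)=\log_2(5/4)$. For $\tau>0$ the quantity $\alpha h(\tau/\alpha)$ increases strictly with $\alpha$. It follows that $F$ is positive on $[0,1)$ and strictly decreasing on $[0,1]$.

If the theorem is false, there is a sequence of $(2,q)$-families with $v\to\infty$, $q/v\to\xi\le\xi_0$ and $\log_2n\ge vF(\xi)-o(v)$. Theorem 1 shows that $\xi>0$. As before we may assume that all members have the same size $k$, and then $k>q$. Put
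\[\xi'=\min\{1,\ \xi+\xi^2/4\},\qquad y=\max\{0,\ \lf(k-\xi'v)/2\rf\}.\]
Then $\log_2(n\La_y)\le vF(\xi')+o(v)$, and hence $\La_y\to0$.

Split the random member $\bB$ into $Y=Y_y$, $Y'=\bB\sm Y_{k-y}$ and a remainder $X$, whose size is at most $\xi'v+2$. By (\ref{priv}), with probability $1-o(1)$ some other member $C'$ contains $Y'$.

Now put $x=k-y$ and $u=v-y$, so that $x/u\ge\xi-o(1)$. Fix a $y$-set $W$. By Proposition \ref{john}, all but at most $2u/x=O(1)$ of the members containing $W$ share more than $x^2/(2u)$ further points with another member containing $W$. So, except with probability $O(\La_y)$, there is a member $C\ne\bB$ which contains $Y$ and a proportion at least $\xi/2-o(1)$ of $\bB\sm Y$. We may choose $C$ as a function of $\bB$ and $Y$. Given these, $X$ is a uniformly random subset of $\bB\sm Y$ of its size. By Chebyshev's inequality, with probability $1-o(1)$,
\[|\bB\sm(C\cup C')|\le|X\sm C|\le(1-\xi/2)\xi'v+o(v).\]
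As $(1-\xi/2)\xi'<\xi$, this is less than $q$ for large $v$, which is a contradiction.

\section{Proof of Theorem 3}

Take a sequence of $(p,0)$-families $\F\subseteq\X_v^k$ with $v^{-1}\log_2n\to R_p$ and $k/v\to u$. We use two observations of D'yachkov \& Rykov \cite{dr}. Deleting one member and all its points leaves a $(p{-}1,0)$-family of size $n-1$ on $v-k$ points. Also, if $\bB$ is split at random into $p$ nearly equal parts then one part is private, so $p\La_{\lc k/p\rc}\ge1$ by (\ref{priv}). These give, respectively,
\begin{equation}R_p\le(1-u)R_{p-1}\qquad\mbox{and}\qquad R_p\le f_p(u).\label{two}\end{equation}

\begin{lem} For $p\ge3$, the function $f_p$ is strictly increasing on $[0,\bar u]$, where $\bar u=1-\bar R_p/\bar R_{p-1}$.\label{mono}\end{lem}

\pf Put $a_p=(p-1)^{p-1}/p^p$. The function $f_p$ is strictly concave, with maximum $c_p=\log_2(1+a_p)$ at $u_p=pa_p/(1+a_p)$. By (\ref{rec}), $\bar u$ is a zero in $(0,1)$ of the strictly concave function $f_p(z)-(1-z)\bar R_{p-1}$, which is negative at $0$ and vanishes at $1$. If this function is positive at $u_p$ then $\bar u<u_p$, as required. Since $\bar R_{p-1}\le c_{p-1}$, it suffices to check that $c_p/c_{p-1}>1-u_p$.

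For $p=3$ the two sides are $0.619\ldots$ and $19/31=0.612\ldots$. For $p\ge4$ we have $pa_p>1/e$ and $a_p\le27/256$, so $1-u_p<0.67$. On the other hand $\log a_p$ is convex in $p$, so $c_p/c_{p-1}\ge a_p/a_{p-1}\ge a_4/a_3>0.71$.\vskip3mm

For the asymptotic bound, we cover members one step at a time. Say that an integer $x$ with $0\le x\le k$ is {\em reached in $i$ steps} if at least $2^{-i}n$ members of $\F$ have at most $x$ points outside the union of some $i$ or fewer other members. Thus $k$ is reached in no steps, while $0$ cannot be reached in $p$ steps or fewer.

\begin{lem} Suppose that $x$ is reached in $i<p$ steps, that $0\le s\le x$, and that $v\binom vs/\binom xs\le2^{-p}n$. Then $x-s-\lf(x-s)^2/v\rf$ is reached in $i+1$ steps.\label{step}\end{lem}

\pf For each of the members $B$ in question, choose an $x$-subset $X_B$ of $B$ which contains its uncovered points. Put $\mu=\lf(x-s)^2/v\rf$, and call $B$ exceptional if no $X_C$ with $C\ne B$ meets $X_B$ in $s+\mu$ points or more. A given $s$-set lies in $X_B$ for at most $v$ exceptional members. This is clear if $\mu=0$, and otherwise follows from Proposition \ref{john} with $\lambda=\mu-1$, after the $s$-set is removed. So there are at most $v\binom vs/\binom xs\le2^{-i-1}n$ exceptional members. For each of the others, add the corresponding $C$ to its partial cover.\vskip3mm

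\noindent{\em Proof of Theorem 3}\quad The inequality $R_p<\bar R_p$ holds for $p=2$ by Theorem 1. Suppose that it holds for $p-1$, but that $R_p\ge\bar R_p$. Then (\ref{two}) gives $u\le1-R_p/R_{p-1}<\bar u$. By Lemma \ref{mono} we have $R_p\le f_p(u)<f_p(\bar u)=\bar R_p$, a contradiction.

Now suppose that (\ref{asy}) fails, so that for some $\sigma>\theta^2$ we have $p^2R_p>\sigma\log_2p$ for infinitely many $p$. Replace each such $p$ by an index which maximizes $j^2R_j$ over $j\le p$. We obtain arbitrarily large $p$ which also satisfy $p^2R_p\ge(p-1)^2R_{p-1}$. For these, (\ref{two}) gives $u<2/p$.

The definition of $\theta$ says that $\int_0^2dz/(\theta^2+z^2)=1$. Choose $\tau$, $\tau'$ and $\eta>0$ such that $\theta^2<\tau<\tau'<\sigma$ and
\begin{equation}\int_0^2\frac{dz}{\tau+z^2}+4\eta<1.\label{int}\end{equation}
Fix one of the above values of $p$, large in terms of these constants, and then take $v$ large. We have $k\le2v/p$ and $\log_2n\ge\sigma vp^{-2}\log_2p$. Starting from $x=k$, we apply Lemma \ref{step} repeatedly, writing $x=\xi v/p$.

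While $\xi\ge\eta$, take $s=\lf\tau'v/p^2\rf$. Then $\binom vs/\binom xs\le(2p/\eta)^s$, so the hypothesis of the lemma holds. The value of $x$ falls by at least $(\tau+\xi^2)v/p^2$, and hence $\int_0^\xi dz/(\tau+z^2)$ falls by at least $1/p$. The number of these steps is therefore at most $p$ times the integral in (\ref{int}).

Once $\xi<\eta$, take $s=\min\{x,\lc v/(3p^2)\rc\}$. Then $\binom vs\le(3ep^2)^{\lc v/(3p^2)\rc}$, and the hypothesis holds because $\sigma>1$. After at most $3\eta p+1$ further steps we reach $0$. By (\ref{int}), fewer than $p$ steps have been used in all. This contradiction establishes (\ref{asy}).

\end{document}
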